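\documentclass[11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator\supp{supp}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\X}{\mathfrak{X}_{pr}}
\newcommand{\e}{\varepsilon}

\title{A prime Banach space with a symmetric basis and no copy of $c_0$ or $\ell_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a uniformly convex Banach space $\X$ with a symmetric basis which is prime: every infinite-dimensional complemented subspace of $\X$ is isomorphic to $\X$. The space contains no isomorphic copy of $c_0$ or of any $\ell_p$.
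\end{abstract}

\maketitle

\section{Introduction}

A.~Pe{\l}czy\'nski proved in \cite{P} that the spaces $c_0$ and $\ell_p$, $1\le p<\infty$, are \emph{prime}, that is, isomorphic to all their infinite-dimensional complemented subspaces. J.~Lindenstrauss \cite{L} added $\ell_\infty$ to this list. By a theorem of I.~Gohberg, A.~Markus and I.~Feldman \cite{GMF}, the compact operators form the only non-trivial closed ideal of operators on $c_0$ and on $\ell_p$, $p<\infty$. These spaces thus combine a symmetric basis with a very simple structure of projections and ideals. It is a long-standing problem whether any other space with a symmetric, or merely an unconditional, basis is prime.

Two kinds of candidates have been studied. J.~Lindenstrauss and L.~Tzafriri proposed the minimal Orlicz sequence spaces (see \cite[Chapter 4]{LT1}), and N.~Kalton \cite{K} showed that some of these are not prime. The second candidate is the space of Th.~Schlumprecht \cite{S}. Each of its infinite-dimensional subspaces contains a complemented copy of the whole space, and G.~Androulakis and Th.~Schlumprecht \cite{AS} proved that it is subsequentially prime. Superreflexive complementably minimal spaces were obtained from it in \cite{CKKM}. None of these spaces is known to be prime.

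A new prime space came instead from the theory of spaces with few operators. W.T.~Gowers and B.~Maurey \cite{GM} built a prime space in which every complemented subspace has finite dimension or finite codimension. Such a space has no unconditional basis. Later S.A.~Argyros and R.~Haydon \cite{AH} constructed a space on which every operator is a scalar plus a compact operator. A.~Manoussakis, A.~Pelczar-Barwacz and M.~\'Swi\c{e}tek \cite{MPS} showed that a space with this property can be saturated with unconditional basic sequences. Hence unconditional structure inside a space does not force a complicated algebra of operators. An unconditional basis of the whole space does produce many projections. The question that remains is whether, outside the classical spaces, all projections of infinite rank can nevertheless have isomorphic ranges.

In this paper we answer this question in the affirmative. We construct a uniformly convex Banach space $\X$ with a $1$-symmetric basis and the following properties.
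\begin{enumerate}
\item Every infinite-dimensional complemented subspace of $\X$ is isomorphic to $\X$.
\item Every infinite-dimensional subspace of $\X$ contains a copy of $\X$ complemented in $\X$, and $\X$ contains no copy of $c_0$ or $\ell_p$, $1\le p<\infty$.
\item The compact operators form the only non-trivial closed ideal of $\mathcal B(\X)$.
\end{enumerate}
Property (1) is our main result (Theorem \ref{main}), and the other two are obtained on the way. To the best of our knowledge, $\X$ is the first prime space with an unconditional basis other than $c_0$ and $\ell_p$. Varying the parameters gives a continuum of totally incomparable examples. We do not decide whether Schlumprecht's space, or any non-classical Orlicz sequence space, is prime.

The norm of $\X$ is a supremum of iterated $\ell_{p_j}$-sums, with $p_j\nearrow2$, indexed by finite trees. The trees are subject to a constraint, in the spirit of saturation under constraints \cite{OS,AM}: a node may have many successors only if the weights used by these successors do not interlace too much. The constraint implies that every seminormalized block sequence has a subsequence normed by trees with rapidly increasing weights. This plays the role of the property of rapidly increasing sequences by which one passes from strictly singular to compact operators in \cite{AH,MPS}. It yields (2) and (3), and it shows that $Y\simeq Y\oplus\X$ for every infinite-dimensional complemented subspace $Y$.

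The main difficulty is the opposite relation $\X\simeq\X\oplus Y$. Pe{\l}czy\'nski's proof uses the isomorphism $\ell_p\simeq\ell_p(\ell_p)$, of which we have no analogue. Instead we build, for each projection $P$, a space $W$ of arrays on whose rows $P$ acts. Along the rows the norm of $W$ passes gradually from that of $\X$ to a Hilbertian norm in which $P$ is also bounded. Such a norm exists by a change of density argument of the kind used in \cite{JJ,RdF}. The space $W$ is defined by two partitions and two weights, much as the spaces of D.~Alspach and S.~Tong \cite{AT}. A colouring built into the constraint ensures that all spaces of this form are complemented in $\X$. Finally, $W\oplus Y\simeq W$ is proved with an operator of the form $(I-P)+P\sigma$, where $\sigma$ is a slowly varying family of shifts. Operators of this form, and the use of slowly varying multipliers, are borrowed from operator $K$-theory, see \cite{HR}.

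We define the space in Section 2 and prove upper and lower estimates for disjoint vectors in Section 3. Section 4 deals with sequences normed by rapidly increasing weights, and Section 5 with the spaces given by two partitions. Projections are studied in Section 6, and the main theorem is deduced in Section 7.

\section{The space $\X$}

The scalars are real and subspaces are closed. We write $(e_k)$ for the unit vector basis of $c_{00}$. For $I,I'\subset\N$, the notation $I<I'$ means $\max I<\min I'$.

\subsection{Parameters}\label{par}
Take an increasing sequence of integers $b_j\ge j+2$ and put
\[
\delta_j=\frac1{b_j},\quad \frac1{p_j}=\frac12+\delta_j,\quad L_j=b_j^2,\quad n_j=2^{L_j},\quad m_j=n_j^{\delta_j}=2^{b_j},\quad G_j=m_1\cdots m_j,
\]
with $G_0=1$. Thus $1<p_1<p_2<\dots$ and $p_j\to2$. We let $(b_j)$ increase so fast that
\begin{equation}\label{growth}
\prod_{j}L_j^{\delta_j}\le2,\qquad m_j\ge2^jG_{j-1},\qquad n_j^{\delta_{j+1}}\le2\qquad(j\in\N).
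\end{equation}

A \emph{pattern} is a non-empty finite set $\Gamma$ together with two partitions $\A_1,\A_2$ of $\Gamma$ and two functions $\kappa_1,\kappa_2:\Gamma\to\N\cup\{0\}$ such that $\min(\kappa_1,\kappa_2)=0$ at every point. List the patterns so that each isomorphism type occurs infinitely often. Identify the underlying sets of the entries of this list with successive subsets of $\N$, placing each set $\Gamma$ so far to the right that
\begin{equation}\label{far}
\kappa_1(j),\kappa_2(j)\le j\quad\text{and}\quad(\#\Gamma)^{\delta_j}\le2\qquad(j\in\Gamma).
\end{equation}
Every integer which has not been used is regarded as a one-point pattern with $\kappa_1=\kappa_2=0$.

For $j\in\N$ and $i\in\{1,2\}$ define the \emph{colour} $c_i(j)=(i,A)$, where $A$ is the class of $j$ in the $i$-th partition of its pattern. Each colour belongs to finitely many $j$. Put $n_{j,i}=2^{b_j(b_j-\kappa_i(j))}$, so that
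\begin{equation}\label{arity}
4\le n_{j,i}\le n_j,\qquad n_{j,i}^{\delta_j}=2^{-\kappa_i(j)}m_j .
\end{equation}

\subsection{Definition}
By a \emph{tree} we mean a finite rooted tree $\T$ with the following data.
\begin{itemize}
\item Each terminal node $u$ carries a coordinate $k(u)\in\N$ and a coefficient $\lambda_u>0$.
\item Each other node $t$ is either \emph{neutral} or \emph{weighted}. A neutral node has exponent $r(t)=2$. A weighted node has a weight $j\in\N$ and a type $i\in\{1,2\}$; its exponent is $r(t)=p_j$ and its colour is $c_i(j)$.
\end{itemize}
We write $S_t$ for the set of immediate successors of $t$, and $\T_t$ for the subtree rooted at $t$. The \emph{support} of a tree is the set of coordinates of its terminal nodes. A \emph{chain} of a tree is the set of weights met along a branch from its root to a terminal node. Define seminorms on $c_{00}$ by
\[
\nu_u(x)=\lambda_u|x(k(u))|\quad(u\text{ terminal}),\qquad
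\nu_t(x)=\Big(\sum_{s\in S_t}\nu_s(x)^{r(t)}\Big)^{1/r(t)}\quad(\text{otherwise}).
\]
The seminorm of $\T$ is the seminorm $\nu$ of its root. The empty tree has seminorm $0$.

\begin{definition}\label{width}
The width $d(t)$ of a weighted node $t$ is the largest $d\ge0$ for which there are distinct $s_1,\dots,s_d\in S_t$ satisfying at least one of the following conditions.
\begin{enumerate}
\item[(a)] Some colour occurs in each of $\T_{s_1},\dots,\T_{s_d}$.
\item[(b)] There are intervals $I_1<\dots<I_d$ such that each of $\T_{s_1},\dots,\T_{s_d}$ has a chain which meets all of these intervals.
\end{enumerate}
\end{definition}

\begin{definition}
A tree with seminorm $\nu$ is admissible if
\begin{enumerate}
\item[(A1)] the weights strictly increase along each branch, starting from the root;
\item[(A2)] for each weighted node $t$, the trees $\T_s$, $s\in S_t$, have pairwise disjoint supports;
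\item[(A3)] $2^{d(t)}\,\#S_t\le n_{j,i}$ for each node $t$ of weight $j$ and type $i$;
\item[(A4)] $\nu(e_k)\le1$ for all $k$.
\end{enumerate}
For $x\in c_{00}$ let $\|x\|$ be the supremum of $\nu(x)$ over all admissible trees. Let $\|x\|_{>J}$ be the supremum over the admissible trees all of whose weights exceed $J$. The space $\X$ is the completion of $(c_{00},\|\cdot\|)$.
\end{definition}

These suprema are finite by (A4). Note that (A2) gives $\nu(e_k)^2=\sum_{k(u)=k}\lambda_u^2$.

\subsection{The analysis of trees}
We use two operations. To \emph{restrict} a tree to a set of terminal nodes is to keep only the branches ending in this set. To \emph{erase} a weight is to make all nodes of this weight neutral. Neither operation increases widths or the numbers $\nu(e_k)$, so both preserve admissibility. If the terminal nodes are covered by several sets, then by the triangle inequality $\nu$ is at most the sum of the seminorms of the corresponding restrictions.

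\begin{lemma}\label{convex}
Suppose that all exponents in a tree are at least $r\geq1$. Then $\xi\mapsto\nu(\xi^{1/r})^r$ is convex and positively homogeneous on the non-negative sequences. In particular
\[
\nu\Big(\sum_kx_k\Big)\le\Big(\sum_k\nu(x_k)^r\Big)^{1/r}
\]
for disjointly supported $x_k$. Consequently $\|x\|_{>J}\le\|x\|_{\ell_{p_{J+1}}}$.
\end{lemma}

\begin{proof}
At a terminal node the function is linear. At any other node $t$ it is the $\ell_{r(t)/r}$-norm of the corresponding non-negative functions of the successors.
\end{proof}

\begin{lemma}\label{erase}
Suppose that for each $j\le J$ the nodes of weight $j$ in an admissible tree have at most $N_j$ successors, where $N_j\ge1$. Let $\nu'$ be the seminorm obtained by erasing the weights $1,\dots,J$. Then
\[
\nu(x)\le\Big(\prod_{j\le J}N_j^{\delta_j}\Big)\nu'(x)\le\Big(\prod_{j\le J}N_j^{\delta_j}\Big)\|x\|_{>J}.
\]
\end{lemma}

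\begin{proof}
On $\mathbb R^N$ we have $\|\cdot\|_{\ell_{p_j}}\le N^{\delta_j}\|\cdot\|_{\ell_2}$, and each weight occurs at most once on a branch.
\end{proof}

\begin{lemma}\label{few}
Let $t$ be a node of weight $j$ and type $i$ in an admissible tree. Then $2^{d(t)+1}\le n_{j,i}$. Moreover, $\#S_t<L_j$ in each of the following cases.
\begin{enumerate}
\item[(a)] Some colour occurs in every $\T_s$, $s\in S_t$.
\item[(b)] There are $L_j$ successive intervals such that every $\T_s$, $s\in S_t$, has a chain meeting all of them.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\#S_t\ge2$, the first claim follows from (A3). Otherwise $d(t)\le1$ and we use $n_{j,i}\ge4$. Hence $d(t)<L_j$. In either of the cases (a) and (b), the inequality $\#S_t\ge L_j$ would give $d(t)\ge L_j$.
\end{proof}

\section{Properties of the basis}

\subsection{Lattice properties}

\begin{proposition}\label{lattice}
The sequence $(e_k)$ is a normalized $1$-symmetric basis of $\X$. The space is $p_1$-convex and $2$-concave with constants $1$, and it is uniformly convex. The basis is not equivalent to the unit vector basis of any $\ell_r$.
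\end{proposition}

\begin{proof}
Symmetry is clear, and $p_1$-convexity follows from Lemma \ref{convex}. Let $x=(\sum_q|x_q|^2)^{1/2}$, with finitely many $x_q\in c_{00}$. Take admissible trees $\T^q$ supported in $\supp x_q$, with seminorms $\nu^q$. In $\T^q$ multiply each coefficient at the coordinate $k$ by $|x_q(k)|/x(k)$, and join these trees under a neutral root. The new tree is admissible, and its value at $x$ is $(\sum_q\nu^q(x_q)^2)^{1/2}$. This proves $2$-concavity. A Banach lattice which is $p$-convex, $1<p\le2$, and $2$-concave with constants $1$ is uniformly convex \cite[Theorem 1.f.1]{LT2}.

For each $j$ one of $n_{j,1},n_{j,2}$ equals $n_j$, so a node of weight $j$ may have $n_j$ terminal successors. Together with Lemmas \ref{convex} and \ref{erase} this gives
\begin{equation}\label{fund}
\Big\|\sum_{k=1}^{n_j}e_k\Big\|\ge m_jn_j^{1/2},\qquad\|x\|\le G_j\|x\|_{\ell_{p_{j+1}}}\qquad(j\in\N).
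\end{equation}
If the basis were equivalent to that of $\ell_r$, the first estimate would give $r<2$ and the second $r\ge2$.
\end{proof}

By symmetry, the norm of $\X$ can be applied to families indexed by any countable set. We do so without further comment.

\subsection{An upper estimate}

\begin{proposition}\label{upper}
Let $\nu$ be the seminorm of an admissible tree $\T$, and let $x_1,\dots,x_n\in c_{00}$ be disjointly supported. Then $\nu(\sum_kx_k)\le\|\sum_k\nu(x_k)e_k\|$. In particular $\|\sum_kx_k\|\le\|\sum_k\|x_k\|e_k\|$.
\end{proposition}

\begin{proof}
Put $x=\sum_kx_k$ and $\mathbf 1=\sum_{k\le n}e_k$. After a restriction we may assume that $\T$ is supported in $\supp x$. Starting from the terminal nodes, we assign to each $t\in\T$ a tree $\Ss^t$ supported in $\{1,\dots,n\}$. It is obtained from a restriction of $\T_t$ by changing coordinates and coefficients, it satisfies (A2), and its seminorm $\mu_t$ satisfies
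\begin{equation}\label{collapse}
\mu_t(\mathbf 1)\ge\nu_t(x),\qquad\mu_t(e_k)\le\nu_t(x_k)\quad(k\le n).
\end{equation}
A terminal node $u$ with $k(u)\in\supp x_k$ receives the coordinate $k$ and the coefficient $\nu_u(x_k)$. If $t$ is neutral, we join the trees $\Ss^s$, $s\in S_t$, under $t$.

Let $t$ be weighted and put $r=r(t)$ and $\beta_k=\sum_{s\in S_t}\mu_s(e_k)^r\le\nu_t(x_k)^r$. For each $k$ with $\beta_k>0$ choose at random one successor $s(k)$, taking $s$ with probability $\pi_{s,k}=\mu_s(e_k)^r/\beta_k$. Restrict $\Ss^s$ to the terminal nodes whose coordinate $k$ satisfies $s(k)=s$, and multiply their coefficients by $\pi_{s,k}^{-1/r}$. The new trees have disjoint supports, and their seminorms $\mu_s'$ satisfy $\sum_s\mu_s'(e_k)^r=\beta_k$.

We have $\mu_s'(\mathbf 1)=\mu_s(\xi_s^{1/r})$, where $\xi_s(k)=\pi_{s,k}^{-1}$ if $s(k)=s$ and $\xi_s(k)=0$ otherwise. The expectation of $\xi_s$ equals $1$ on the support of $\Ss^s$. By (A1), all exponents in $\Ss^s$ are at least $r$. Hence Lemma \ref{convex} and Jensen's inequality give
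\[
\mathbb E\sum_s\mu_s'(\mathbf 1)^r\ge\sum_s\mu_s(\mathbf 1)^r\ge\nu_t(x)^r .
\]
Fix an outcome for which the sum is at least $\nu_t(x)^r$, and join the non-empty new trees under $t$. This gives \eqref{collapse}.

The tree assigned to the root inherits (A1) and (A3) from $\T$. Divide each of its coefficients at the coordinate $k$ by $\nu(x_k)$. By \eqref{collapse} we obtain an admissible tree whose value at $\sum_k\nu(x_k)e_k$ is at least $\nu(x)$.
\end{proof}

\subsection{A lower estimate}

\begin{definition}
A sequence $(\T^k)_k$ of non-empty admissible trees is separated if their supports are pairwise disjoint, no colour occurs in two of them, and any two non-empty chains $C,C'$ of different trees satisfy $C<C'$ or $C'<C$.
\end{definition}

\begin{proposition}\label{lower}
If $(\T^k)_k$ is separated, with seminorms $\nu^k$, then $\|\sum_k\nu^k(x)e_k\|\le4\|x\|$ for all $x\in c_{00}$.
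\end{proposition}

\begin{proof}
Put $a=\sum_k\nu^k(x)e_k$ and let $\Ss$ be an admissible tree. We modify $\Ss$ in two steps and then substitute the trees $\T^k$ for its terminal nodes. At each stage $\mu$ and $\mu_t$ denote the seminorms of the current tree.

\textbf{Step 1.} Let $B_j$ be the set of those $k$ for which $\T^k$ contains a weight at most $j$. No weight occurs in two of the trees, so $\#B_j\le j$. Let $t\in\Ss$ have weight $j$, and let $a'$ be obtained from $a$ by deleting the coordinates in $B_j$. By Lemma \ref{convex} with $r=p_j$ and H\"older's inequality,
\[
\mu_t(a)\le(j+1)^{\delta_j}\Big(\mu_t(a')^2+\sum_{k\in B_j}\mu_t(e_k)^2a(k)^2\Big)^{1/2}.
\]
Replace $\Ss_t$ by a tree with a neutral root and the following successors: the restriction of $\Ss_t$ to the coordinates outside $B_j$, if it is non-empty, and, for each $k\in B_j\cap\supp\Ss_t$, a terminal node with coordinate $k$ and coefficient $\mu_t(e_k)$. The new subtree has the same support and the same values at the vectors $e_k$. It has no new colours, and each of its chains is contained in an old one. So the whole tree remains admissible.

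Do this for all nodes of weight $1$, then for all nodes of weight $2$, and so on. The value at $a$ decreases by a factor of at most $\prod_j(j+1)^{\delta_j}\le2$. In the resulting tree, all weights on a branch ending at the coordinate $k$ are smaller than all weights of $\T^k$.

\textbf{Step 2.} For each weighted node $t$, group its successors in pairs, with at most one left single, and insert a neutral node between $t$ and each group. Widths do not increase, and the value at $a$ decreases by a factor of at most $\prod_j2^{\delta_j}\le2$. Before this step $\#S_t$ was at most $n_{j,i}2^{-d(t)}$, which is an even integer by Lemma \ref{few}. Hence after it
\begin{equation}\label{room}
2^{d(t)+1}\,\#S_t\le n_{j,i}.
\end{equation}

\textbf{Step 3.} Replace each terminal node $u$ of $\Ss$ by a copy of $\T^{k(u)}$ with coefficients multiplied by $\lambda_u$. The value of the new tree at $x$ is $\mu(a)$. Condition (A1) holds by Step 1, and (A2) and (A4) hold because the supports of the $\T^k$ are disjoint. By \eqref{room}, it remains to show that the width of a weighted node $t$ of $\Ss$ increases by at most $1$.

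A given colour occurs in at most one $\T^k$, and by (A2) this tree is attached to at most one of the trees $\Ss_s$, $s\in S_t$. This settles condition (a) of Definition \ref{width}.

Now take $d$ chains and intervals $I_1<\dots<I_d$ as in condition (b). Each of these chains consists of a part in $\Ss$ followed by a chain $C$ of some $\T^k$, and by (A2) the $d$ indices $k$ are distinct. Suppose that the part in $\Ss$ misses $I_q$ for some $q<d$. Then $C$ meets $I_q$, and since weights increase along the branch, $C$ also meets $I_d$. As the trees are separated, this can happen for at most one of the $d$ chains. Thus the parts in $\Ss$ of $d-1$ of the chains meet all of $I_1,\dots,I_{d-1}$, as required.

The new tree is therefore admissible, and the value of the original tree at $a$ is at most $4\|x\|$.
\end{proof}

\section{Rapidly increasing weights}

The next inequality is the purpose of condition (b) in Definition \ref{width}.

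\begin{lemma}\label{key}
Let $1\le J_0<J_1<\dots<J_D$, where $D=L_{J_0}$. Then for all $x\in c_{00}$
\[
\|x\|\le2\|x\|_{>J_0}+\sum_{q=1}^DG_{J_{q-1}}\|x\|_{>J_q}.
\]
\end{lemma}

\begin{proof}
Take an admissible tree and put $I_q=(J_{q-1},J_q]$. For $1\le q\le D$ let $U_q$ be the set of terminal nodes whose chain misses $I_q$. Let $U_0$ be the set of the remaining terminal nodes.

For $q\ge1$ the restriction to $U_q$ has no weights in $I_q$. By Lemma \ref{erase} its value at $x$ is at most $G_{J_{q-1}}\|x\|_{>J_q}$. In the restriction to $U_0$ every chain meets all of $I_1,\dots,I_D$. By (A1) and Lemma \ref{few}(b), each of its nodes of weight $j\le J_0$ has fewer than $L_j$ successors. By Lemma \ref{erase} and \eqref{growth}, its value at $x$ is at most $2\|x\|_{>J_0}$.
\end{proof}

\begin{proposition}\label{subseq}
Every seminormalized weakly null sequence in $\X$ has a subsequence $(y_k)$ for which there are $V,R\in\mathcal B(\X)$ with $Ve_k=y_k$ and $RV=I$.
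\end{proposition}

\begin{proof}
Passing to a subsequence $(y_k)$, choose a seminormalized block sequence $(x_k)$ with $\|y_k-x_k\|\to0$. The numbers $\theta_J=\limsup_k\|x_k\|_{>J}$ are non-increasing in $J$.

Suppose that $\theta_J\to0$, and let $\e>0$. Choose $J_0$ with $2\theta_{J_0}<\e$ and put $D=L_{J_0}$. Then choose successively $J_1,\dots,J_D$ with $G_{J_{q-1}}\theta_{J_q}<\e/D$. Lemma \ref{key} gives $\limsup_k\|x_k\|\le2\e$, which is false for small $\e$. So there is $c>0$ with $\theta_J>c$ for all $J$.

We can now pass inductively to a further subsequence, with $\sum_k\|y_k-x_k\|<c/8$, and find admissible trees $\T^k$ supported in $\supp x_k$ with $\nu^k(x_k)>c$. At each step we take the weights of $\T^k$ so large that they exceed all weights used before and carry none of the colours used before. Then $(\T^k)$ is separated.

By the Hahn--Banach theorem there are functionals $f_k$ with $f_k(x_k)=1$ and $|f_k|\le\nu^k/c$. By Proposition \ref{lower} the operator $R_0x=\sum_kf_k(x)e_k$ has norm at most $4/c$. By Proposition \ref{upper} the formula $V_0e_k=x_k$ defines a bounded operator, and $R_0V_0=I$. The operator $V$ given by $Ve_k=y_k$ satisfies $\|V-V_0\|<c/8$. Hence $R_0V$ is invertible, and we put $R=(R_0V)^{-1}R_0$.
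\end{proof}

\begin{corollary}\label{minimal}
Every infinite-dimensional subspace of $\X$ contains a copy of $\X$ complemented in $\X$. The space $\X$ contains no copy of $c_0$ or $\ell_r$, $1\le r<\infty$. The compact operators form the only non-trivial closed ideal of $\mathcal B(\X)$.
\end{corollary}

\begin{proof}
By reflexivity, every infinite-dimensional subspace contains a normalized weakly null sequence, and Proposition \ref{subseq} gives the first statement. Reflexivity excludes $c_0$ and $\ell_1$. For $1<r<\infty$, a copy of the basis of $\ell_r$ would have a subsequence equivalent to $(e_k)$, contrary to Proposition \ref{lattice}.

If $T$ is not compact, there is a normalized weakly null sequence $(y_k)$ with $\inf_k\|Ty_k\|>0$. Apply Proposition \ref{subseq} to $(y_k)$ and then to the corresponding subsequence of $(Ty_k)$. Since the basis is symmetric, we obtain $V$ and $R$ with $RTV=I$. So every proper ideal consists of compact operators. As $\X$ has a basis, every non-zero closed ideal contains all compact operators.
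\end{proof}

\begin{remark}
Bases with the subsequence property of Proposition \ref{subseq} were studied in \cite{FPR}. By the results of that paper, the constant of equivalence cannot be chosen independently of the normalized block sequence.
\end{remark}

\section{Spaces defined by two partitions}

This is the only section in which the colours and the two types of nodes play a role.

\begin{proposition}\label{two}
Let $\Gamma$ be the union of disjoint non-empty finite sets $\Gamma_n$, $n\in\N$. For $i=1,2$ let $\alpha_i:\Gamma\to(0,\infty)$, and let $\A_i$ be a partition of $\Gamma$ each of whose classes is contained in some $\Gamma_n$. Let $W$ be the completion of $c_{00}(\Gamma)$ under the norm
\[
\|w\|_W=\max_{i=1,2}\Big\|\big(\|(\alpha_iw)|_A\|_{\ell_2}\big)_{A\in\A_i}\Big\|.
\]
Then $W$ is isomorphic to a complemented subspace of $\X$.
\end{proposition}

\begin{proof}
Rescaling the coordinates and passing to an equivalent norm, we may assume that $\alpha_i=2^{-\kappa_i}$, with integer-valued $\kappa_i$ and $\min(\kappa_1,\kappa_2)=0$. Then each $\Gamma_n$ is a pattern. So we may assume that $\Gamma\subset\N$ and that the $\Gamma_n$ are distinct entries of the list fixed in Section \ref{par}. Note that $|w(j)|\le\|w\|_W$ for all $j\in\Gamma$.

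Choose disjoint sets $F_j\subset\N$, $j\in\Gamma$, with $\#F_j=n_j$, and put
\[
z_j=n_j^{-1/p_j}\sum_{k\in F_j}e_k,\qquad z_j^*(y)=n_j^{1/p_j-1}\sum_{k\in F_j}y(k).
\]
The operators $Vw=\sum_jw(j)z_j$ and $Ry=(z_j^*(y))_{j\in\Gamma}$ satisfy $RV=I$. It suffices to show that both are bounded.

\textbf{The operator $R$.} Fix $i$. For $j\in\Gamma$ split $F_j$ into $n_{j,i}$ sets of equal size. Let $t_j$ be a node of weight $j$ and type $i$ with $n_{j,i}$ neutral successors, which compute the $\ell_2$-norms on these sets. Its width is $0$. By H\"older's inequality and \eqref{arity},
\[
\nu_{t_j}(y)\ge n_{j,i}^{1/p_j-1}\Big(\frac{n_j}{n_{j,i}}\Big)^{-1/2}\sum_{k\in F_j}|y(k)|\ge\alpha_i(j)|z_j^*(y)|.
\]
For $A\in\A_i$ let $\T^A$ be the tree with a neutral root and successors $t_j$, $j\in A$. Its only colour is $(i,A)$, and its chains are the singletons $\{j\}$, $j\in A$. Hence the trees $\T^A$, $A\in\A_i$, are separated. Proposition \ref{lower} gives $\|Ry\|_W\le4\|y\|$.

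\textbf{The operator $V$.} By Lemma \ref{convex} and \eqref{growth},
\begin{equation}\label{ztail}
\|z_j\|_{>j}\le n_j^{\delta_{j+1}-\delta_j}\le2/m_j .
\end{equation}
Let $w\in c_{00}(\Gamma)$, $y=Vw$, and take an admissible tree supported in $\bigcup_jF_j$. We divide its terminal nodes into three sets. A terminal node with coordinate in $F_j$ belongs to $U_0$ if its branch contains no node of weight $j$. It belongs to $U_i$, $i=1,2$, if its branch contains a node of weight $j$ and type $i$. Let $\nu^0,\nu^1,\nu^2$ be the seminorms of the three restrictions.

The restriction to the nodes of $U_0$ with coordinates in $F_j$ does not contain the weight $j$. By Lemma \ref{erase}, \eqref{ztail} and \eqref{growth} we get $\nu^0(z_j)\le2G_{j-1}/m_j\le2^{1-j}$. Hence $\nu^0(y)\le2\|w\|_W$.

Let $i\in\{1,2\}$, $A\in\A_i$ and $y_A=\sum_{j\in A}w(j)z_j$. We claim that
\begin{equation}\label{class}
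\nu^i(y_A)\le16\,\|(\alpha_iw)|_A\|_{\ell_2}.
\end{equation}
Restrict the tree to the nodes of $U_i$ with coordinates in $\bigcup_{j\in A}F_j$, and put $J=\min A-1$. Every branch now passes through a node of colour $(i,A)$, whose weight exceeds $J$. By Lemma \ref{few}(a), each node of weight $j'\le J$ has fewer than $L_{j'}$ successors. Erasing the weights up to $J$, we obtain an admissible tree with seminorm $\nu'$ such that $\nu^i(y_A)\le2\nu'(y_A)$. Its exponents are at least $p_{J+1}$, and $(\#A)^{\delta_{J+1}}\le2$ by \eqref{far}. So Lemma \ref{convex} and H\"older's inequality give
\[
\nu^i(y_A)\le4\Big(\sum_{j\in A}w(j)^2\nu'(z_j)^2\Big)^{1/2}.
\]
Fix $j\in A$ and restrict the last tree to the coordinates in $F_j$. Then every branch passes through a node of weight $j$ and type $i$. Thus the nodes of weight $j$ have at most $n_{j,i}$ successors. Again by Lemma \ref{few}(a), the nodes of weight $j'<j$ have fewer than $L_{j'}$ successors. By Lemma \ref{erase}, \eqref{arity} and \eqref{ztail},
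\[
\nu'(z_j)\le2\,n_{j,i}^{\delta_j}\,\|z_j\|_{>j}\le4\alpha_i(j).
\]
This proves \eqref{class}.

Proposition \ref{upper}, applied to the vectors $y_A$, now gives $\nu^i(y)\le16\|w\|_W$ for $i=1,2$. Altogether $\|Vw\|\le34\|w\|_W$.
\end{proof}

\section{Projections on the space $\X$}

We use Krivine's form of Grothendieck's inequality \cite[Theorem 1.f.14]{LT2}. For every bounded operator $A$ between Banach lattices and all finite families $(x_s)$,
\begin{equation}\label{krivine}
\Big\|\Big(\sum_s|Ax_s|^2\Big)^{1/2}\Big\|\le K_G\|A\|\,\Big\|\Big(\sum_s|x_s|^2\Big)^{1/2}\Big\|,
\end{equation}
where $K_G$ is the Grothendieck constant. The following lemma is a standard change of density, cf.\ \cite{JJ,RdF}. We include the proof.

\begin{lemma}\label{density}
Let $A_1,A_2\in\mathcal B(\X)$ have norm at most $1$, and suppose that their matrices have finitely many non-zero entries in each row and each column. Then there are numbers $h_l>0$ such that the norm $\|x\|_H=(\sum_lh_l^2x(l)^2)^{1/2}$ satisfies $\|A_ix\|_H\le2K_G\|x\|_H$ for $x\in c_{00}$ and $i=1,2$.
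\end{lemma}

\begin{proof}
For $g\in[0,\infty)^{\N}$ and $f\in c_{00}\subset\X^*$ put $Q_g(f)=\sum_lg(l)f(l)^2$. Let $\Lambda$ be the set of all $g$ with $Q_g(f)\le\|f\|^2$ for every such $f$. It is a compact convex subset of $[0,1]^{\N}$. The lattice $\X^*$ is $2$-convex with constant $1$, by Proposition \ref{lattice} and \cite[Proposition 1.d.4]{LT2}. Hence $\|f\|^2=\max_{g\in\Lambda}Q_g(f)$.

Fix $g\in\Lambda$ and $i$. Consider the functions
\[
g'\longmapsto K_G^2\sum_sQ_{g'}(f_s)-\sum_sQ_g(A_i^*f_s),
\]
where $(f_s)$ is a finite family in $c_{00}$. They form a convex cone of continuous affine functions on $\Lambda$, and by \eqref{krivine} each has a non-negative maximum. By the minimax theorem, all of them are non-negative at one point of $\Lambda$. Averaging the points obtained for $i=1,2$, we find $\tilde g\in\Lambda$ with $Q_g(A_i^*f)\le2K_G^2Q_{\tilde g}(f)$ for all $f\in c_{00}$ and both $i$.

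Start with $g_0=(2^{-l})_l\in\Lambda$, and put $g_{q+1}=\tilde g_q$ and $g=\sum_{q\ge0}2^{-q}g_q$. Then $g$ is strictly positive and $Q_g(A_i^*f)\le4K_G^2Q_g(f)$. By duality, $h_l=g(l)^{-1/2}$ is as required.
\end{proof}

\begin{proposition}\label{absorb}
If $Y$ is a complemented subspace of $\X$, then $\X\oplus Y\simeq\X$.
\end{proposition}

\begin{proof}
Let $P$ be a projection onto $Y$ and let $0<\e<1$. Below, $C$ denotes constants depending only on $\|P\|$. For two operators we write $A\approx B$ if $\|A-B\|\le C\e$. We shall construct a space $W$ which is isomorphic to a complemented subspace of $\X$ and satisfies $W\oplus Y\simeq W$ if $\e$ is small.

\textbf{Step 1. A tridiagonal approximation.}
The basis is shrinking. So we can split $\N$ inductively into finite intervals $I_1<I_2<\dots$, with coordinate projections $E_n$, such that
\[
\|E_{>n+1}PE_n\|+\|E_nPE_{>n+1}\|\le2^{-n}\e,\qquad\text{where }E_{>n}=I-E_1-\dots-E_n .
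\]
Put $E_0=0$ and
\[
T_d=\sum_nE_{n+d}PE_n\quad(d=-1,0,1),\qquad T=T_{-1}+T_0+T_1 .
\]
Averaging over signs shows that $\|T_d\|\le\|P\|$. We have $\|T-P\|\le\e$, and hence $T^2\approx T$. Apply Lemma \ref{density} to suitable multiples of $T$ and $T^2-T$. We obtain a norm $\|\cdot\|_H$ with
\begin{equation}\label{hilb}
\|Tx\|_H\le C\|x\|_H,\qquad\|(T^2-T)x\|_H\le C\e\|x\|_H\qquad(x\in c_{00}).
\end{equation}
Choose positive integers $\rho_1<\rho_2<\dots$ such that, for all $x$ supported in $I_n$,
\begin{equation}\label{rho}
\|x\|_H\le2^{\rho_n-n}\|x\|,\qquad\|x\|\le2^{\rho_n-n}\|x\|_H .
\end{equation}

\textbf{Step 2. A space of arrays.}
For a finitely supported array $w=(w(l,s))_{l\in\N,\,s\in\Z}$, write $w_s=w(\cdot,s)$ for its rows and $w^l=w(l,\cdot)$ for its columns. Put
\[
\|w\|_a=\big\|\big(\|w^l\|_{\ell_2}\big)_l\big\|,\qquad
\|w\|_b=\big\|\big(2^s\|E_nw_s\|_H\big)_{n,s}\big\|.
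\]
Let $\mathcal W$ be the completion of the space of such arrays under the norm $\|w\|_{\mathcal W}=\max(\|w\|_a,\|w\|_b)$.

Call $w$ \emph{low} if $E_nw_s=0$ whenever $s>-\rho_n$, and \emph{high} if $E_nw_s=0$ whenever $s<\rho_n$. We always have $\|E_nw_s\|\le\|w\|_a$ and $2^s\|E_nw_s\|_H\le\|w\|_b$. Summing over $n$ and $s$ and using \eqref{rho}, we get
\begin{equation}\label{lowhigh}
\|w\|_b\le2\|w\|_a\ \text{ if $w$ is low},\qquad\|w\|_a\le2\|w\|_b\ \text{ if $w$ is high}.
\end{equation}

Let $T$ and $T_d$ act on arrays row by row. Then
\begin{equation}\label{Tarr}
\|T\|_{\mathcal W\to\mathcal W}\le C\qquad\text{and}\qquad T^2\approx T\ \text{ on }\mathcal W .
\end{equation}
Indeed, for $\|\cdot\|_a$ this follows from \eqref{krivine}. For $\|\cdot\|_b$ let $A$ be $T$ or $\e^{-1}(T^2-T)$. By \eqref{hilb},
\[
\|E_nAw_s\|_H\le C\sum_{|n'-n|\le2}\|E_{n'}w_s\|_H ,
\]
and we use the symmetry of the norm of $\X$.

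\textbf{Step 3. Slowly varying shifts.}
Let $(f_s)_{s\in\Z}$ be the standard basis of $\ell_2(\Z)$ and let $Uf_s=f_{s+1}$. For $a\in\Z$ define an isometry $\tau_a$ by $\tau_af_s=f_{s+1}$ for $s\ge a$ and $\tau_af_s=f_s$ for $s<a$. Its range is the orthogonal complement of $f_a$.

Fix an integer $N\ge\pi/\e$ and even integers $a_0>a_1>\dots$ with $a_k\le-\rho_{(k+1)N}$. Let $O_k$ be the cyclic permutation which sends $f_s$ to $f_{s+1}$ for $a_{k+1}\le s<a_k$, sends $f_{a_k}$ to $f_{a_{k+1}}$, and fixes the other basis vectors. Then $O_k\tau_{a_k}=\tau_{a_{k+1}}$. The cycle has odd length, so $O_k$ is a rotation. Hence $O_k=\exp B_k$, where $B_k$ is a skew-symmetric matrix supported in $[a_{k+1},a_k]^2$ with $\|B_k\|\le\pi$. For $n=kN+q\geq1$, $0\le q<N$, put
\[
\sigma_n=\exp(qB_k/N)\,\tau_{a_k},\qquad v_n=\exp(qB_k/N)\,f_{a_k}.
\]
These have the following properties.
\begin{enumerate}
\item[(S1)] $\sigma_n$ is an isometry whose range is the orthogonal complement of the unit vector $v_n$.
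\item[(S2)] $\|\sigma_{n+1}-\sigma_n\|\le\e$ and $\|v_{n+1}-v_n\|\le\e$.
\item[(S3)] The vector $v_n$ and the ranges of $\sigma_n-U$ and $\sigma_n^*-U^{-1}$ are supported in $(-\infty,-\rho_{n+1}]$.
\item[(S4)] The vector $v_n$ and the ranges of $\sigma_n-I$ and $\sigma_n^*-I$ are supported in $[a_{k+1},\infty)$.
\end{enumerate}
For (S3), note that the matrix of $\sigma_n-U$ is supported in $(-\infty,a_k]^2$ and that $a_k\le-\rho_{n+1}$. For (S4), the matrix of $\sigma_n-I$ is supported in $[a_{k+1},\infty)^2$.

Define operators $\sigma,\sigma^*$ on $\mathcal W$, and $V:\X\to\mathcal W$, $V^*:\mathcal W\to\X$, by the following formulas for $l\in I_n$:
\[
(\sigma w)^l=\sigma_nw^l,\quad(\sigma^*w)^l=\sigma_n^*w^l,\quad(Vx)^l=x(l)v_n,\quad(V^*w)(l)=\langle w^l,v_n\rangle .
\]
All four are contractions with respect to $\|\cdot\|_a$ and the norm of $\X$. Acting on columns, $U$ and $U^{-1}$ have norm at most $2$ on $\mathcal W$. By (S3), the arrays $(\sigma-U)w$, $(\sigma^*-U^{-1})w$ and $Vx$ are low. So \eqref{lowhigh} shows that the four operators have norm at most $6$. By (S1),
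\begin{equation}\label{relations}
\sigma^*\sigma=I,\quad\sigma\sigma^*=I-VV^*,\quad V^*V=I,\quad\sigma^*V=0,\quad V^*\sigma=0 .
\end{equation}
We claim that
\begin{equation}\label{comm}
T\sigma\approx\sigma T,\qquad T\sigma^*\approx\sigma^*T,\qquad TV\approx VP,\qquad V^*T\approx PV^*.
\end{equation}
Indeed, $T\sigma-\sigma T=T_{-1}\Delta_{-1}+T_1\Delta_1$, where $\Delta_d$ applies $\sigma_n-\sigma_{n+d}$ to the columns indexed by $I_n$ (we put $\sigma_0=\sigma_1$ and $v_0=v_1$). By (S2) and \eqref{krivine}, $\|T_d\Delta_dw\|_a\le C\e\|w\|_a$. By (S3), the columns of $T_d\Delta_dw$ indexed by $I_{n+d}$ are supported in $(-\infty,-\rho_{n+d}]$, so this array is low. Now \eqref{lowhigh} gives the first relation. The second is proved in the same way.

Similarly, $(TV-VT)x$ is the sum over $d=\pm1$ of $T_d$ applied to the array with columns $x(l)(v_n-v_{n+d})$, $l\in I_n$. It is low, and its norm is at most $C\e\|x\|$. Finally, $(V^*T-TV^*)w$ is the sum over $d=\pm1$ of $T_d$ applied to the vector with coordinates $\langle w^l,v_{n+d}-v_n\rangle$, $l\in I_n$. Its norm is at most $C\e\|w\|_a$. Since $T\approx P$ on $\X$, the claim follows.

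\textbf{Step 4. The space $W$.}
By (S4) there are integers $R_n\ge0$ such that, whenever $|n'-n|\le1$, the vector $v_{n'}$ and the ranges of $\sigma_{n'}-I$ and $\sigma_{n'}^*-I$ are supported in $[-R_n,\infty)$. Put
\[
\Gamma=\bigcup_n\,I_n\times\{s\in\Z:s\ge-R_n\}.
\]
Let $W\subset\mathcal W$ be the closure of the arrays supported in $\Gamma$. The operators $V$, $T(\sigma-I)$ and $T(\sigma^*-I)$ take values in $W$.

We check that Proposition \ref{two} applies to $W$. Call the sets $I_n\times\{s\}$ contained in $\Gamma$ \emph{cells}. Split $\Gamma$ into the finite rectangles $I_n\times[-R_n,\rho_n)$ and the cells with $s\ge\rho_n$. Let $\A_2$ be the partition into cells, with $\alpha_2(l,s)=2^sh_l$. On each rectangle let $\A_1$ be the partition into columns, with $\alpha_1=1$. On the remaining cells let $\A_1$ and $\alpha_1$ agree with $\A_2$ and $\alpha_2$.

Denote by $\|\cdot\|'$ the norm which Proposition \ref{two} associates with these data. Clearly
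\[
\|w\|_b\le\|w\|'\le\|w\|_a+\|w\|_b .
\]
Write $w=w'+w''$, where $w'$ is supported in the rectangles and $w''$ is high. Then $\|w'\|_a\le\|w\|'$, and $\|w''\|_a\le2\|w\|'$ by \eqref{lowhigh}. So $\|\cdot\|'$ is equivalent to the norm of $W$. Hence $\X\simeq W\oplus Z$ for some Banach space $Z$.

\textbf{Step 5. The isomorphism.}
By Step 4, the operators
\[
\Theta=(I-T)+T\sigma,\qquad\Theta'=(I-T)+T\sigma^*
\]
map $W$ into $W$. From \eqref{Tarr}, \eqref{relations} and \eqref{comm} we obtain
\begin{align*}
\Theta'\Theta&\approx(I-T)+T\sigma^*\sigma=I,\\
\Theta\Theta'&\approx(I-T)+T\sigma\sigma^*=I-TVV^*\approx I-VPV^*,\\
\Theta'V&=(I-T)V\approx V(I-P),\\
PV^*\Theta&\approx P(I-P)V^*+PV^*\sigma=0 .
\end{align*}
Define $\Phi:W\oplus_\infty Y\to W$ and $\Psi:W\to W\oplus_\infty Y$ by
\[
\Phi(w,y)=\Theta w+Vy,\qquad\Psi w=(\Theta'w,\,PV^*w).
\]
The four relations above, together with $V^*V=I$, show that $\Phi\Psi\approx I$ and $\Psi\Phi\approx I$. The constants depend only on $\|P\|$. So if $\e$ was chosen small enough, both products are invertible, and $\Phi$ is an isomorphism. Therefore
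\[
\X\oplus Y\simeq W\oplus Y\oplus Z\simeq W\oplus Z\simeq\X .\qedhere
\]
\end{proof}

\section{Primeness of the space $\X$}

\begin{theorem}\label{main}
The space $\X$ is a uniformly convex prime Banach space with a $1$-symmetric basis. It contains no isomorphic copy of $c_0$ or $\ell_p$, $1\le p<\infty$.
\end{theorem}

\begin{proof}
In view of Proposition \ref{lattice} and Corollary \ref{minimal}, only primeness remains to be shown. Let $Y$ be an infinite-dimensional complemented subspace of $\X$. By Corollary \ref{minimal}, $Y\simeq\X\oplus Y'$ for some $Y'$. The symmetric basis gives $\X\simeq\X\oplus\X$, so
\[
Y\simeq\X\oplus\X\oplus Y'\simeq\X\oplus Y .
\]
By Proposition \ref{absorb}, the last space is isomorphic to $\X$.
\end{proof}

Since $\X$ is reflexive, every complemented subspace of $\X^*$ is isomorphic to the dual of a complemented subspace of $\X$. Hence $\X^*$ is prime as well. Recall that two Banach spaces are totally incomparable if they have no isomorphic infinite-dimensional subspaces.

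\begin{corollary}
There is a family of continuum many pairwise totally incomparable, uniformly convex, prime Banach spaces with symmetric bases, none of which contains $c_0$ or any $\ell_p$.
\end{corollary}

\begin{proof}
The conditions imposed on $(b_j)$ in Section \ref{par} are inherited by its subsequences. For an infinite set $M\subset\N$, let $\mathfrak X_M$ be the space built from $(b_j)_{j\in M}$, and let $\varphi_M(n)$ be the norm of $\sum_{k\le n}e_k$ in $\mathfrak X_M$. Let $j\in M\setminus M'$. Applying \eqref{fund} in the two spaces and using \eqref{growth}, we get
\[
\varphi_M(n_j)\ge m_jn_j^{1/2},\qquad\varphi_{M'}(n_j)\le2G_{j-1}n_j^{1/2}\le2^{1-j}m_jn_j^{1/2}.
\]
So if $M\setminus M'$ is infinite, the bases of the two spaces are not equivalent. If the spaces had isomorphic infinite-dimensional subspaces, two applications of Proposition \ref{subseq} would produce a sequence equivalent to both bases. It remains to let $M$ run through an almost disjoint family of cardinality continuum.
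\end{proof}

\begin{thebibliography}{CKKM}

\bibitem[AT]{AT} D.~Alspach and S.~Tong, \emph{Subspaces of $L_p$, $p>2$, determined by partitions and weights}, Studia Math. 159 (2003).

\bibitem[AS]{AS} G.~Androulakis and Th.~Schlumprecht, \emph{The Banach space $S$ is complementably minimal and subsequentially prime}, Studia Math. 156 (2003).

\bibitem[AH]{AH} S.A.~Argyros and R.G.~Haydon, \emph{A hereditarily indecomposable $\mathcal L_\infty$-space that solves the scalar-plus-compact problem}, Acta Math. 206 (2011).

\bibitem[AM]{AM} S.A.~Argyros and P.~Motakis, \emph{A reflexive hereditarily indecomposable space with the hereditary invariant subspace property}, Proc. London Math. Soc. 108 (2014).

\bibitem[CKKM]{CKKM} P.G.~Casazza, N.J.~Kalton, D.~Kutzarova and M.~Masty{\l}o, \emph{Complex interpolation and complementably minimal spaces}, in: Interaction between Functional Analysis, Harmonic Analysis, and Probability, Dekker, 1996.

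\bibitem[FPR]{FPR} V.~Ferenczi, A.M.~Pelczar and C.~Rosendal, \emph{On a question of Haskell P.~Rosenthal concerning a characterization of $c_0$ and $\ell_p$}, Bull. London Math. Soc. 36 (2004).

\bibitem[GMF]{GMF} I.C.~Gohberg, A.S.~Markus and I.A.~Feldman, \emph{Normally solvable operators and ideals associated with them}, Amer. Math. Soc. Transl. 61 (1967).

\bibitem[GM]{GM} W.T.~Gowers and B.~Maurey, \emph{Banach spaces with small spaces of operators}, Math. Ann. 307 (1997).

\bibitem[HR]{HR} N.~Higson and J.~Roe, \emph{Analytic $K$-homology}, Oxford University Press, 2000.

\bibitem[JJ]{JJ} W.B.~Johnson and L.~Jones, \emph{Every $L_p$ operator is an $L_2$ operator}, Proc. Amer. Math. Soc. 72 (1978).

\bibitem[K]{K} N.J.~Kalton, \emph{Minimal and strongly minimal Orlicz sequence spaces}, Illinois J. Math. 34 (1990).

\bibitem[L]{L} J.~Lindenstrauss, \emph{On complemented subspaces of $m$}, Israel J. Math. 5 (1967).

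\bibitem[LT1]{LT1} J.~Lindenstrauss and L.~Tzafriri, \emph{Classical Banach Spaces I}, Springer, 1977.

\bibitem[LT2]{LT2} J.~Lindenstrauss and L.~Tzafriri, \emph{Classical Banach Spaces II}, Springer, 1979.

\bibitem[MPS]{MPS} A.~Manoussakis, A.~Pelczar-Barwacz and M.~\'Swi\c{e}tek, \emph{An unconditionally saturated Banach space with the scalar-plus-compact property}, J. Funct. Anal. 272 (2017); arXiv:1609.06506.

\bibitem[OS]{OS} E.~Odell and Th.~Schlumprecht, \emph{On the richness of the set of $p$'s in Krivine's theorem}, in: Geometric Aspects of Functional Analysis, Birkh\"auser, 1995.

\bibitem[P]{P} A.~Pe{\l}czy\'nski, \emph{Projections in certain Banach spaces}, Studia Math. 19 (1960).

\bibitem[RdF]{RdF} J.L.~Rubio de Francia, \emph{Factorization theory and $A_p$ weights}, Amer. J. Math. 106 (1984).

\bibitem[S]{S} Th.~Schlumprecht, \emph{An arbitrarily distortable Banach space}, Israel J. Math. 76 (1991).

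\end{thebibliography}

\end{document}
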